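# Convexity and rotational symmetry of translating graphs without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every entire translating graph over $\mathbb R^n$, $n\le 7$, is convex and rotationally symmetric about an affine subspace. The bound on $n$ is sharp for convexity. In every dimension, a complete translating graph over a convex domain is convex, unless it is entire and blows down to a singular stable minimal cone. Both results rest on a structure theorem for mean convex ancient flows that assumes no noncollapsing, pinching, or curvature bound.

## 1. Introduction

Let $n\ge2$ and $e=e_{n+1}$. A *translating graph* over a domain $\Omega\subset\mathbb R^n$ is the graph $M$ of a solution of
$$\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=\frac1{\sqrt{1+|Du|^2}} .$$
Then $M+te$ is a mean curvature flow with $H>0$. We call $M$ *complete* if it is closed in $\mathbb R^{n+1}$, and *entire* if $\Omega=\mathbb R^n$. The principal curvatures are $\lambda_1\le\dots\le\lambda_n$.

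### Previous results

Jingze Zhu [Zh] proved that a convex, noncollapsed, uniformly 3-convex translator with a tip is $SO(n-1)$-symmetric. Choi, Haslhofer and Hershkovits [CHH] classified noncollapsed translators in $\mathbb R^4$. The strongest result in this direction is due to Bamler and Lai [BL2]. They classified all ancient flows whose blow-down is a multiplicity-one cylinder, and showed that these are convex and rotationally symmetric.

It remains to decide which translators have such a blow-down. A nonflat convex translator does exactly when it is entire, or equivalently noncollapsed [Wa, BLL]. Convexity of mean convex translators was known in the following cases:

- for $n=2$ (Spruck–Xiao [SX]);
- for uniformly 2-convex entire graphs (Spruck–Sun [SpS]);
- with bounded curvature and at most two distinct principal curvatures (Bourni–Langford–Tinaglia [BLT]);
- with finite entropy and the pinching $|A|\le CH$ (Lee–Naff–Zhu [LNZ]).

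In the other direction, Dávila, del Pino and Wei [DPW] constructed nonconvex entire translating graphs for every $n\ge8$.

### New results

**Theorem A.** *Let $M$ be a complete translating graph over a convex domain $\Omega\subset\mathbb R^n$. Then $M$ is convex, unless all of the following hold: $n\ge8$, $\Omega=\mathbb R^n$, and every blow-down of the flow $M+te$ is a nonflat stable minimal cone invariant under translation by $\mathbb Re$.*

In particular, entire translating graphs are convex for $n\le7$, which is sharp by [DPW]. Complete translating graphs over slabs are convex in every dimension.

**Corollary B.** *Let $M$ be an entire translating graph. Suppose that $n\le7$, or that $\lambda_1+\dots+\lambda_{n-1}\ge0$. Then $M$ is convex, noncollapsed, and $SO(m+1)$-symmetric for some $1\le m\le n-1$. Up to a Euclidean factor, it is a bowl soliton or one of the entire translators of Hoffman–Ilmanen–Martín–White [HIMW]. If $M$ is uniformly $k$-convex, one can take $m+1\ge n-k+2$.*

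The translators in [Zh] are entire graphs, so the case $k=3$ contains the main theorem of [Zh]. The $(n-1)$-convex case of the corollary can also be assembled from [LNZ], [BLL] and [BL2]. What is new is that for $3\le n\le7$ no hypothesis is needed beyond the equation.

An *admissible flow* is a family of smooth closed domains $K_t\subset\mathbb R^{n+1}$, $-\infty<t<T\le\infty$, such that:

- the boundaries $M_t\neq\emptyset$ form a smooth mean curvature flow, properly embedded in spacetime;
- $H>0$, with the mean curvature vector pointing into $K_t$;
- the swept region $U=\bigcup_tK_t$ is convex.

**Theorem C.** *For an admissible flow, exactly one of the following holds.*

1. *$U=\mathbb R^{n+1}$ and the blow-down is a multiplicity-one sphere or cylinder. The flow is convex, noncollapsed and rotationally symmetric.*
2. *$U=\mathbb R^{n+1}$, $n\ge7$, and every blow-down is a nonflat stable minimal cone.*
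3. *$U$ lies in a slab, and every blow-down is a hyperplane of multiplicity two.*

This extends Wang's dichotomy for convex flows [Wa] to mean convex flows.

The use of one-sided minimization and a sheeting theorem follows White [Wh1]. His results concern blow-ups of compact flows, so we prove the sheeting theorem we need, by a different argument (§4). The other main steps are a thickness bound for flows that blow down to double planes (§6) and a maximum principle in slabs (§7). The preprint [BL2] is used only to pass from a cylindrical blow-down to convexity, symmetry and classification.

## 2. Quoted results

Besides standard varifold and parabolic theory, we use the following.

**(Q1)** [Hu, Il, Wh3] Integral Brakke flows with uniformly bounded area ratios subconverge, and their spacetime supports converge locally in the Hausdorff sense. Gaussian density ratios are monotone, and are constant only for self-similar flows. If a limit of smooth flows has Gaussian density one at a point, the convergence is smooth near that point.

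**(Q2)** [Wi], extending [SS]. Consider stationary integral $n$-varifolds in an open subset of $\mathbb R^{n+1}$ whose regular part is stable, and which have no tangent cone supported on three or more half-hyperplanes with a common boundary. Their singular sets have dimension at most $n-7$, and are empty if $n\le6$. If a sequence of them converges to a multiple of a hyperplane, then on compact sets the supports are eventually disjoint unions of smoothly converging graphs.

**(Q3)** J. J. Zhu [Z], extending [CM2]. Let $V$ be an integral $n$-varifold in $\mathbb R^{n+1}$ with $\vec H=-x^\perp/2$, finite entropy, connected support, orientable regular part, and $\mathcal H^{n-1}(\operatorname{sing}V)=0$. If $H\ge0$ on the regular part, then $V$ is a stationary cone or is supported on a cylinder $S^m(\sqrt{2m})\times\mathbb R^{n-m}$.

**(Q4)** If one blow-down of an ancient flow is a multiplicity-one cylinder $S^m\times\mathbb R^{n-m}$, $m\geq 1$, then the blow-down is unique [CM3, BL1]. By [BL2], the flow is then convex, noncollapsed, and $SO(m+1)$-symmetric about a translate of the axis. Up to a Euclidean factor it is a shrinking sphere, an ancient oval, a bowl, or a translator from [HIMW].

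**(Q5)** [Wh2, Appendix] On a smooth flow with $H>0$, the ratio $\lambda_1/H$ has no negative spacetime local minimum.

**Notation.** The normal $\nu$ points out of $K_t$. For a unit vector $\omega$, let $C_r(x,\omega)$ be the open cylinder with centre $x$, axis direction $\omega$, radius $r$ and half-height $r$. Put $C_r=C_r(0,e_1)$, $P=\{x_1=0\}$ and $D_r=P\cap B_r(0)$.

## 3. Limit flows

In an admissible flow $K_t\subset\operatorname{int}K_s$ for $s<t$. The hypersurfaces $M_s$, $s\le t$, foliate $U\setminus\operatorname{int}K_t$.

**Lemma 3.1.** *Admissible flows have the following properties.*

*(a) If $E$ is bounded and open with $\mathcal H^n(\partial E)<\infty$, then $\mathcal H^n(M_t\cap E)\le\mathcal H^n(\partial E\setminus\operatorname{int}K_t)$.*

*(b) If $x\notin K_t$, the component $W$ of $B_r(x)\setminus K_t$ containing $x$ has volume at least $c(n)r^{n+1}$.*

*(c) $\int_{-\infty}^T\int_{M_t\cap B}H\,d\mathcal H^n\,dt\le|B|$ for every ball $B$.*

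*Proof.* Fix $t'\in(t,T)$ and a large ball $B$. Choose a smooth convex domain $U'\Subset U$ containing $K_t\cap\overline B$. On $B\setminus K_{t'}$, let $Z$ be the normal $\nu$ of the foliation inside $U'$, and $D\operatorname{dist}(\cdot,U')$ outside $U'$.

Then $|Z|\le1$. Moreover $\operatorname{div}Z\ge0$ as a distribution, since this holds in both regions and the normal jump across $\partial U'$ is nonnegative. Mollify $Z$ and apply the divergence theorem. For any $G\Subset B$ of finite perimeter that is disjoint from $K_t$, we obtain
$$\mathcal H^n(\Gamma)\le\mathcal H^n(\partial^*G\setminus\Gamma),$$
whenever $\Gamma\subset M_t\cap\partial^*G$ is a set on which the outer normal of $G$ is $-\nu$.

Taking $G=E\setminus K_t$ gives (a). For (b), take $G=W\cap B_\rho(x)$, with volume $v(\rho)>0$. Its perimeter is at most $2v'(\rho)$ for almost every $\rho<r$. The isoperimetric inequality gives $v'\ge cv^{n/(n+1)}$, and (b) follows. Part (c) is the coarea formula, because the leaves move with speed $H$. ∎

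By (a), area ratios are bounded by a dimensional constant. So a sequence $K^i$ of admissible flows subconverges, for $t<T\le\liminf T_i$, to an integral Brakke flow $\mu_t$ with spacetime support $\mathcal S$.

After passing to a further subsequence, the complement of $\mathcal S$ is the disjoint union of two open sets $\mathcal I$ and $\mathcal O$. Compact subsets of $\mathcal I$ eventually lie inside the spacetime track of $K^i$, and compact subsets of $\mathcal O$ eventually lie outside it. Denote the time slices by $S_t,I_t,O_t$, and put $K_t=S_t\cup I_t$. We call this a *limit flow*, and identify measures that agree for almost every time.

The sets $K_t$ and $I_t$ are nonincreasing in $t$. Limit points of $K^i_t$ lie in $K_t$, and each point of $K_t$ is a limit of points of $K^i_s$ whenever $s<t$.

Limit flows *converge* if the measures $d\mu_t\,dt$ converge weakly and the tracks of $K_t$ converge locally in the Hausdorff sense. By a diagonal argument, the class of limit flows is compact. It is invariant under rigid motions, time translations and parabolic dilations.

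Let $V_t$ be the varifold of $\mu_t$. Lower semicontinuity and Fatou's lemma turn (a) and (c) into
$$\mu_t(E)\le\mathcal H^n(\partial E\setminus I_t),\tag{3.1}$$
$$\int_{-\infty}^T\|\delta V_t\|(B)\,dt\le|B|.\tag{3.2}$$

A limit flow is *static* if $T=\infty$, both $\mu_t$ and $K_t$ are independent of $t$, and $V=V_t$ is stationary. Tangent cones of static flows are static flows.

**Lemma 3.2.** *A limit flow with $T=\infty$ has translates $K_{t_j+\,\cdot}$, with $t_j\to+\infty$, that converge to a static flow. The same holds with $t_j\to-\infty$.*

*Proof.* In any limit of such translates, $K_t$ is constant by monotonicity. By (3.2), $V_t$ is stationary for almost every $t$. Brakke's inequality then makes $\mu_t$ nonincreasing, so a second limit of translates is static. Diagonalize. ∎

**Lemma 3.3.** *There is $\varepsilon=\varepsilon(n)\in(0,10^{-2})$ such that static flows have the following properties.*

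*(a) At a regular point of $S$, the multiplicity $\theta$ equals the number $q$ of sides of $S$ lying in $O$.*

*(b) $V$ satisfies the hypotheses of (Q2).*

*(c) If $S\cap C_4\subset\{|x_1|\le\varepsilon\}$ and $S$ meets $\overline{C_1}$, then $S\cap C_3$ consists of one or two disjoint graphs over $D_3$. They have $C^2$ norm at most $10^{-2}$ and total multiplicity at most two.*

*(d) If $S$ lies in a slab, it consists of at most two hyperplanes.*

*Proof.* (a) Applying (3.1) to thin neighbourhoods of a small piece of $S$ gives $\theta\le q\le2$. If $\theta=1$, the approximating flows converge smoothly by (Q1), so $q=1$.

(b) Let $\zeta\ge0$ be supported in a smooth domain $D\Subset\operatorname{reg}S$. Over $D$, let $E$ extend to normal distance $\delta+s\zeta$ on each side lying in $O$, and to distance $\delta$ on each side lying in $I$. Let $\delta\to0$ in (3.1). By (a), the total area of the graphs of $s\zeta$ on the $O$-sides is minimized at $s=0$ among small $s\ge0$. Hence $\int|A|^2\zeta^2\le\int|\nabla\zeta|^2$ on each component. This is stability.

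Suppose a tangent cone consists of three or more half-hyperplanes with a common boundary. By stationarity, each complementary wedge has angle less than $\pi$. By (a), one of the wedges lies in $O$.

In its two-dimensional cross-section, take the triangle with two unit sides along the edges of the wedge. Its third side has length $\ell<2$. Apply (3.1) to the product of the $\delta$-neighbourhood of this triangle with $B_R^{n-1}$. Divide by $|B^{n-1}_R|$, and let $R\to\infty$ and $\delta\to0$. This gives
$$\theta_1+\theta_2\le(q_1-1)+(q_2-1)+\ell,$$
where the indices refer to the two edges. This contradicts (a).

(c) As $\varepsilon\to0$, such varifolds subconverge in $C_4$ to a positive multiple of $P$, by the constancy theorem. So (Q2) gives the graphs. Applying (3.1) to $(-2\varepsilon,2\varepsilon)\times D_3$ bounds the total multiplicity.

(d) Apply (c) at scales tending to infinity. ∎

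## 4. A sheeting theorem

Given $\Lambda>0$ and an admissible flow, call $(x,t,r,\omega)$ a *configuration* if $t+\Lambda r^2<T$ and
$$K_t\cap C_{4r}(x,\omega)\subset\{y:|\langle y-x,\omega\rangle|\le\varepsilon r\},\qquad K_{t+\Lambda r^2}\cap C_r(x,\omega)\ne\emptyset .$$
Call it *bad* if the two points $x\pm r\omega/2$ can be joined in $C_r(x,\omega)\setminus K_t$.

**Proposition 4.1.** *For some $\Lambda=\Lambda(n)$ there are no bad configurations.*

*Proof.* Put $\sigma=\varepsilon/100$.

*Step 1: choice of a counterexample.* Starting from a bad configuration, replace it whenever possible by a bad configuration $(x',t',\sigma r,\omega')$ with
$$|x'-x|\le3r,\qquad t\le t'\le t+\Lambda r^2/2.$$
This process stops. Otherwise the centres and times converge to a point of $\mathbb R^{n+1}\times(-\infty,T)$. Near that point the domains $K_s$ satisfy a uniform interior ball condition, so there are no configurations of very small radius.

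If the proposition is false, we obtain $\Lambda_i\to\infty$ and flows $K^i$ with bad configurations that cannot be replaced. Normalize these configurations to be $(0,0,1,e_1)$.

*Step 2: static limits.* By Lemma 3.2 and a diagonal argument, after passing to a subsequence there are times
$$s_i\in[1,\Lambda_i/3],\qquad s_i'\in[2\Lambda_i/3,\Lambda_i-1]$$
such that $K^i_{s_i+\,\cdot}$ and $K^i_{s_i'+\,\cdot}$ converge to static flows $K$ and $K'$. We have $K'\subset K$ and $K\cap C_4\subset\{|x_1|\le\varepsilon\}$, and $K'$ meets $\overline{C_1}$. So Lemma 3.3(c) applies to both flows. The regions above the top graph and below the bottom graph lie in $O$.

Suppose $K$ has two graphs. Each has multiplicity one, so the region between them lies in $I$. Their middle graph over $\overline{D_1}$ then lies in $K^i_{s_i}\subset K^i_0$ for large $i$. This contradicts badness.

Therefore $K\cap C_3$ is a single graph $\Sigma=\{x_1=f\}$. Since $K'\cap C_3$ contains a graph, it also equals $\Sigma$.

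For $y\in\Sigma$ over $\overline{D_2}$, let $\omega_y$ be the unit normal close to $e_1$. Inside $C_{4\sigma}(y,\omega_y)$, the graph $\Sigma$ is within $\varepsilon\sigma/2$ of its tangent plane at $y$. Also $s_i+\Lambda_i\sigma^2\le s_i'$. Hence, for large $i$ and all such $y$, the quadruple $(y,s_i,\sigma,\omega_y)$ is a configuration. By Step 1 it is not bad.

*Step 3: contradiction.* Fix $\delta\ll\sigma$ and put $G^\pm=C_2\cap\{\pm(x_1-f)>\delta\}$. For large $i$ these sets miss $K^i_{s_i}$.

By badness, a path $\gamma$ in $C_1\setminus K^i_{s_i}$ joins $e_1/2$ to $-e_1/2$. For $z$ on $\gamma$, let $W(z)$ be the component of $B_{\sigma/4}(z)\setminus K^i_{s_i}$ containing $z$. By Lemma 3.1(b), $W(z)$ has too much volume to lie in $\{|x_1-f|\le\delta\}$. So it meets $G^+$ or $G^-$.

Each of these two conditions is open along $\gamma$, and each holds at one endpoint. Hence some $W(z)$ meets both $G^+$ and $G^-$. Then $B_{\sigma/4}(z)$ contains a point $y\in\Sigma$, and so lies in $C_\sigma(y,\omega_y)$. Each set $G^\pm\cap C_\sigma(y,\omega_y)$ is connected and contains $y\pm\sigma\omega_y/2$. Thus $(y,s_i,\sigma,\omega_y)$ is bad, contradicting Step 2. ∎

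**Theorem 4.2.** *Suppose admissible flows $K^i$ converge to a limit flow with $K_t=P$ for $a<t<b$. On each compact subset of $\mathbb R^{n+1}\times(a,b)$, for large $i$,*
$$K^i_t=\{f^i_-\le x_1\le f^i_+\},$$
*where $f^i_-<f^i_+$ converge smoothly to zero.*

*Proof.* Fix $(x,t)\in P\times(a,b)$. Choose $r$ with $a<t-r^2$ and $t+(\Lambda+2)r^2<b$, and put $t_1=t+r^2$. For large $i$, $(x,t_1,r,e_1)$ is a configuration. By Proposition 4.1, the points $x\pm re_1/2$ lie in different components $W^\pm$ of $C_r(x,e_1)\setminus K^i_{t_1}$. Any other component has volume $o(1)$, so by Lemma 3.1(b) it misses $C_{r/2}(x,e_1)$.

For $t-r^2<s<t_1$, the hypersurface $M^i_s$ is disjoint from $K^i_{t_1}$. In $C_{r/2}(x,e_1)$ it therefore splits into two properly embedded smooth flows $M^i_s\cap W^\pm$.

Each segment crossing the cylinder in direction $e_1$ meets $K^i_{t_1}$, and hence meets both of these flows. So each of the two limit measures is at least $\mathcal H^n\llcorner P$. By (3.1), their sum is at most $2\mathcal H^n\llcorner P$. Both flows thus converge to $P$ with multiplicity one, and (Q1) makes the convergence smooth. ∎

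## 5. Blow-downs

Fix an admissible flow, translated so that $T>0$ and $0\in M_0$. A *blow-down* is a limit, for $t<0$, of the flows $R_i^{-1}K_{R_i^2t}$ with $R_i\to\infty$.

**Proposition 5.1.** *All blow-downs are of the same one of three types:*

- *multiplicity-one cylinders $S^m\times\mathbb R^{n-m}$ with $m\ge1$;*
- *nonflat stable minimal cones, with singular set of dimension at most $n-7$;*
- *double planes, meaning that $K_t$ is a fixed hyperplane, of multiplicity two.*

*Along the regular part the convergence is smooth, with one or two sheets.*

*Proof.* By (Q1) a blow-down is self-similar. Its slice $V$ at time $-1$ satisfies $\vec H=-x^\perp/2$ and has nonempty support $\Sigma$. The sets $\mathcal I$ and $\mathcal O$ are unions of components of the complement of $\mathcal S$, so they are self-similar too. Write $I=I_{-1}$ and $O=O_{-1}$. Monotonicity in time gives
$$aO\subset O\quad(a\ge1),\qquad aI\subset I\quad(0<a\le1).\tag{5.1}$$

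*Regularity.* Tangent flows at $(x,-1)$ are static and are given by the tangent cones of $V$ at $x$. Suppose one of them is supported on a hyperplane. If its multiplicity is one, (Q1) gives smooth convergence near $(x,-1)$.

Otherwise it is a double plane, by Lemma 3.3(a). In some fixed neighbourhood of $(x,-1)$, the approximating flows then eventually consist of two graphs with uniformly bounded derivatives. Indeed, if this failed, a diagonal sequence of dilations would contradict Theorem 4.2. The two limit graphs are ordered and touch at $(x,-1)$. By the strong maximum principle and self-similarity they coincide. They move in opposite directions, so $H=0$ there.

By Lemma 3.3(b), a static cone that is translation invariant along a subspace of dimension greater than $n-7$ is a hyperplane. The standard stratification by tangent cones now gives $\dim\operatorname{sing}\Sigma\le n-7$.

*Case 1: $H\not\equiv0$ on a component $\Sigma'$ of $\operatorname{reg}\Sigma$.* This component has multiplicity one, and $H\ge0$ for the normal pointing into $O$. The singular set is $\mathcal H^{n-1}$-null and area ratios are bounded, so a cutoff argument shows that $\Sigma'$ itself defines a varifold with $\vec H=-x^\perp/2$. By (Q3), its closure is a cylinder $Y$.

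Along $\Sigma'$, the outer side of $Y$ lies in $O$ and the inner side in $I$. By (5.1), $\Sigma\setminus Y$ lies in the union of the axis of $Y$ and the rays through $Y\setminus\Sigma'$. This union is $\mathcal H^n$-null, so $\Sigma=Y$.

*Case 2: $H\equiv0$ on $\operatorname{reg}\Sigma$.* Then $x^\perp=0$ almost everywhere, so $V$ is a stationary cone. Translating in time shows that it is a static flow, so it is stable. It is not a multiplicity-one hyperplane, since by monotonicity the original flow would then be flat.

Finally, each of the three types is closed under limits. For nonflat cones this follows from Lemma 3.3(c). The set of blow-downs is compact and connected, so only one type occurs. ∎

## 6. Double planes force a slab

**Theorem 6.1.** *If the blow-downs of an admissible flow are double planes, then $U$ lies in a slab.*

Throughout this section we assume the blow-downs are double planes. By monotonicity, all Gaussian density ratios of the flow are at most $2$. We will bound the distance between the two sheets by a maximum principle.

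Fix a small $\eta=\eta(n)>0$. A point $X=(x,t)$ of the flow is *$\rho$-flat* if, in some Euclidean coordinates centred at $x$, there are functions $f_-<f_+$ on $D_\rho\times[t-\rho^2,t]$ with
$$K_s\cap C_\rho=\{f_-(\cdot,s)\le x_1\le f_+(\cdot,s)\},$$
$$|Df_\pm|+\rho|D^2f_\pm|\le\eta,\qquad (f_+-f_-)(0,t)\le\eta\rho .$$
It is *flat* if it is $\rho$-flat for some $\rho$.

At a flat point, let $d(X)$ be the distance from $x$ to the other sheet at time $t$. This is the least positive critical value of $|\cdot-x|$ on $M_t$, so it does not depend on the choices. It is smooth near $X$. If $X$ is $\rho$-flat and $2d(X)/\eta\le\rho'\le\rho$, then $X$ is also $\rho'$-flat.

**Lemma 6.2.** *At flat points, $(\partial_t-\Delta_{M_t})\sqrt d\ge0$.*

*Proof.* Let $\phi$ be the ambient distance to the other sheet. Let $\kappa_j$ be the principal curvatures of that sheet at the foot point, with respect to $D\phi$. Since the sheet moves by mean curvature,
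$$\partial_t\phi-\Delta_{\mathbb R^{n+1}}\phi=\sum_j\Big(\kappa_j-\frac{\kappa_j}{1+\phi\kappa_j}\Big)\ge0 .$$
Also $D^2\phi(D\phi,\cdot)=0$, and $\phi|D^2\phi|\le\frac12$ for small $\eta$. Since $1-\langle\nu,D\phi\rangle^2=|\nabla d|^2$, we get
$$(\partial_t-\Delta_{M_t})d=\partial_t\phi-\Delta_{\mathbb R^{n+1}}\phi+D^2\phi(\nu,\nu)\ge-\frac{|\nabla d|^2}{2d}.$$
This is the claimed inequality. ∎

**Lemma 6.3.** *Suppose rescaled translates of the flow converge to a double plane for $t<0$. There are numbers $w_i>0$ with the following property. On any compact subset of $\mathbb R^{n+1}\times(-\infty,0)$, all points of the $i$-th flow are eventually $1$-flat, and both $d$ and the gap $f^i_+-f^i_-$ equal $(1+o(1))w_i$.*

*Proof.* Theorem 4.2 gives flatness, and shows that the ratio of $d$ to the gap $g_i=f^i_+-f^i_-$ tends to $1$. The gap is positive and decreasing in $t$. It solves a linear parabolic equation whose coefficients converge locally smoothly to those of the heat equation.

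Put $w_i=g_i(0,-1)$. The Harnack inequality bounds $g_i/w_i$ locally for $t\le-2$, and monotonicity bounds it for later times. A subsequence converges to a solution $g\ge0$ of the heat equation on $\mathbb R^n\times(-\infty,0)$, with $g(0,-1)=1$ and $\partial_tg\le0$.

By the strong maximum principle and monotonicity, $g>0$. The Li–Yau inequality for positive ancient solutions gives $|Dg|^2/g\le\partial_tg\le0$. So $g\equiv1$. ∎

**Lemma 6.4.** *There is $C_0=C_0(n)\ge2$ with the following property. Suppose $X_i$ is $\rho_i$-flat and $d(X_i)/\rho_i\to0$. After rescaling by $\rho_i^{-1}$ about $X_i$, a subsequence converges for $t<0$ to a double plane through the origin. On each compact subset of $\mathbb R^{n+1}\times(-\infty,0)$, all points of the rescaled flows are eventually $1$-flat and have $d\le C_0\,d(X_i)/\rho_i$.*

*Proof.* In the rescaled charts, the two graphs subconverge smoothly on compact subsets of $D_1\times(-1,0]$. Their limits are ordered and touch at the spacetime origin.

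So the Gaussian density ratios of the limit flow at the origin tend to at least $2$ at small scales. They are at most $2$ at all scales. Hence the limit is self-similar for $t<0$. It therefore equals its tangent flow, which is the common tangent plane of the two graphs, doubled.

The Harnack inequality in the chart $D_1\times[-1,0]$ bounds the gap at $(0,-\frac12)$ by $C(n)$ times the gap at $(0,0)$. The latter is at most $2d(X_i)/\rho_i$. Lemma 6.3 now gives the conclusion. ∎

For $t<0$, let $x_t\in M_t$ be a point nearest to the origin. For large $|t|$ the point $(x_t,t)$ is flat, and we put $w(t)=d(x_t,t)$. Apply Lemma 6.3 to blow-down sequences. For every fixed $L$, as $t\to-\infty$, all points $(y,s)$ of the flow with $|y|\le L\sqrt{|t|}$ and $4t\le s\le t$ are $\sqrt{|t|}$-flat, and
$$d(y,s)=(1+o(1))\,w(t).\tag{6.1}$$
The same estimate holds for the gap.

Iterating (6.1) shows that $w$ grows more slowly than any positive power of $|t|$. Also, the ball $B_{|x_t|}(0)$ lies between the sheets. So for large $|t|$,
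$$|x_t|\le w(t)\le|t|^{1/4}.\tag{6.2}$$

The maximum principle requires flatness slightly beyond the parabolic scale.

**Lemma 6.5.** *There is $c>0$ such that, for large $\tau$, every point of $M_{-\tau}$ with $|x|^2\le c\tau\log\tau$ is flat.*

*Proof.* Put
$$a=\frac1{8\log C_0},\quad N=\lfloor a\log\tau\rfloor,\quad\rho=\sqrt{\frac{\tau}{2N}},\quad t_j=-\frac\tau2-j\rho^2,\quad R=\sqrt\tau\,\log\tau .$$
Then $t_N=-\tau$, $N\rho=o(R)$, and $C_0^N\tau^{1/4}\le\tau^{3/8}=o(\rho)$.

By Theorem 4.2, (6.1) and (6.2), after a rotation $K_{-R^2}\cap C_R$ is a layer between two graphs over $D_R$. The graphs have height $o(R)$ and slope $o(1)$, and their gap is at most $2R^{1/2}=o(\rho)$. This layer contains $K_t\cap C_R$ for every $t\ge-R^2$.

Call a point of $M_{t_j}\cap C_R$ *$j$-good* if it is $\rho$-flat and has $d\le C_0^j\tau^{1/4}$. The point $x_{t_0}$ is $0$-good. Its projection $p_0\in D_R$ satisfies $|p_0|=o(\rho)$.

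*Claim.* For large $\tau$ the following holds for all $j<N$. Suppose a $j$-good point lies over $p$, where $|p-p_0|\le N\rho$. Then over each $p'$ with $|p'-p|\le\rho$ there is a point of $M_{t_{j+1}}\cap C_R$, and every such point is $(j+1)$-good.

Suppose the claim fails along a sequence $\tau\to\infty$. Rescale by $\rho^{-1}$ about the $j$-good points. By Lemma 6.4, the flows subconverge to a double plane. The rescaled layers converge to $P$, so that plane is $P$. The points in question lie in the layer, so after rescaling they lie in $B_2(0)$ at time $-1$. Theorem 4.2 gives their existence, and Lemma 6.4 shows that they are $(j+1)$-good. This proves the claim.

By induction, all points of $M_{-\tau}\cap C_R$ over the disc $|p-p_0|\le N\rho$ are flat. Since $(N\rho)^2=N\tau/2$, we may take $c=a/4$. ∎

*Proof of Theorem 6.1.* We first show that $w$ stays bounded as $t\to-\infty$. Write $\tau=-t$, and for large $\tau$ set
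$$\Phi=\frac{|x|^4}{(c\tau\log\tau)^2}+\frac{2(n+2)^2}{c^2\log\tau}.$$
On any mean curvature flow, $(\partial_t-\Delta)|x|^2=-2n$ and $(\partial_t-\Delta)|x|^4\ge-4(n+2)|x|^2$. Therefore
$$(\partial_t-\Delta)\Phi\ge\frac{2|x|^4/\tau-4(n+2)|x|^2+2(n+2)^2\tau}{(c\tau\log\tau)^2}\ge0 .$$

By (6.2), we can fix $t_*$ so negative that Lemma 6.5 applies for all $t\le t_*$ and $\Phi(x_{t_*},t_*)\le\frac14$. For $s\ll t_*$, put $L^2=4(2n+1)$ and
$$\Psi=\frac{|x|^2+2n(t-s)}{L^2|s|}.$$
Then $(\partial_t-\Delta)\Psi=0$, $\Psi\ge0$ for $t\ge s$, and $\Psi(x_{t_*},t_*)\le\frac14$.

Consider the compact part of the flow where $s\le t\le t_*$ and $|x|^2\le c\tau\log\tau$. All its points are flat. On its parabolic boundary,
$$\sqrt d\ \ge\ \sqrt{w(s)/2}\,\,(1-\Phi-\Psi).\tag{6.3}$$
Indeed, $\Phi\ge1$ on the lateral boundary. At time $s$, either $\Psi\ge1$, or $|x|\le L\sqrt{|s|}$ and then $d\ge w(s)/2$ by (6.1).

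By Lemma 6.2 and the maximum principle, (6.3) holds throughout. At $(x_{t_*},t_*)$ it gives
$$w(s)\le8\,w(t_*)\qquad\text{for all }s\ll t_* .$$

Any closed ball in $U$ lies in $K_s$ for very negative $s$, between two sheets whose gap is $(1+o(1))w(s)$. So the convex set $U$ has finite inradius. The width of a convex body is at most a dimensional multiple of its inradius. Applying this to $U\cap B_R$ and letting $R\to\infty$ shows that $U$ lies in a slab. ∎

*Proof of Theorem C.* Apply Proposition 5.1. If $U\ne\mathbb R^{n+1}$, then $U$ lies in a half-space. Every blow-down then lies in a half-space whose boundary contains the origin. This excludes cylinders and nonflat stationary cones.

In the cylindrical case, (Q4) gives (1). A nonflat cone is singular at its vertex, which forces $n\ge7$ and gives (2). In the remaining case, Theorem 6.1 gives (3). ∎

## 7. Translating graphs in a slab

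**Theorem 7.1.** *Let $M$ be a translating graph over a convex domain $\Omega\subset\{|x_1|<b\}$, with $u\to+\infty$ at $\partial\Omega$. Then $M$ is convex.*

Let $K_0$ be the epigraph. Then $K_t=K_0+te$ is admissible, and $H=-\langle\nu,e\rangle$. Put $\mathcal L=\Delta+\nabla_{e^\top}$ and $\nu_1=\langle\nu,e_1\rangle$. On any translator with velocity $e$,
$$\mathcal Lx_1=0,\qquad(\mathcal L+|A|^2)\nu_1=0,\qquad(\mathcal L+|A|^2)A=0.\tag{7.1}$$

Extend $\nu$ to $\Omega\times\mathbb R$ by vertical translation. The field $\exp(x_{n+1})\nu$ is divergence free. Integrating over $E\cap K_0$ gives
$$\mathcal H^n(M\cap E)\le\exp(\operatorname{diam}E)\,\mathcal H^n(\partial E\cap K_0)\tag{7.2}$$
for every ball $E$.

Consequently, a static limit of translates of the flow, dilated by factors at least $1$, cannot coincide in a ball with a multiplicity-two hyperplane. Otherwise the right side of (7.2), suitably rescaled, would tend to zero while the left side would not.

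The next lemma is related to the compactness theorem in [HIMW].

**Lemma 7.2.** *For any $p_j\in M$, a subsequence of $M-p_j$ converges smoothly near $0$. The limit either has $H(0)>0$ or coincides with $P$ near $0$.*

*Proof.* Let $K'$ be a limit flow of $K_t-p_j$. It moves by translation with velocity $e$, and $0\in S'_0$.

Suppose first that $0\in I'_{-a}\cap O'_a$ for some $a>0$. Then the graph functions $u_j$ of $M-p_j$ are defined and bounded by $a$ on a fixed ball about $0$. The interior gradient estimate for graphical flows [CM1], applied to $u_j+t$, bounds $Du_j$ on a smaller ball. This gives smooth convergence with $H(0)>0$.

Otherwise, by monotonicity, $0\in S'_t$ for all $t\le0$ or for all $t\ge0$. Use Lemma 3.2 to take a static limit $K''$ as $t\to-\infty$ or $t\to+\infty$, respectively. Then $0\in S''$, and $S''$ lies in a slab. By Lemma 3.3(d), $P$ is a component of $S''$. By (7.2) it has multiplicity one, so it has one side in $I''$ and the other in $O''$.

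In the first case $O''\subset O'_t$ for all $t$. In the second case $I''\subset I'_t$ for all $t$. Either way, near $0$ the set $S'_0$ lies on one side of $P$.

A tangent flow of $K'$ at the spacetime origin is thus a static cone in a half-space, and so equals $P$. By (7.2) it has multiplicity one. Now (Q1) gives smooth convergence near $0$. The strong maximum principle for $\mathcal Lx_1=0$ shows that the limit coincides with $P$ there. ∎

*Proof of Theorem 7.1.* By Lemma 7.2, $|A|$ is bounded on $M$. By elliptic estimates, so are its derivatives. Hence pointed translates of $M$ subconverge smoothly to complete connected immersed translators in a slab, with $H\ge0$.

Suppose $M$ is not convex, so that $\beta=\sup_M(-\lambda_1/H)\in(0,\infty]$. We claim that for some $\gamma\in(0,\beta)$,
$$|\nu_1|\ge\tfrac12\quad\text{wherever}\quad-\lambda_1>\gamma H.\tag{7.3}$$
If not, there are points $p_j$ with $|\nu_1(p_j)|<\frac12$ and $(-\lambda_1/H)(p_j)\to\beta$. The limit in Lemma 7.2 is then not $P$, so it has $H(0)>0$. Thus $\beta<\infty$, and $\lambda_1/H$ has a negative local minimum on the limit. This contradicts (Q5).

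Now define
$$v=\frac{(-\lambda_1-\gamma H)_+}{\max\{|\nu_1|,\frac12\}},\qquad v_*=\sup_Mv\in(0,\infty).$$
Pass to a pointed limit $M'$ on which $v$ attains its maximum $v_*$. Property (7.3) persists on $M'$.

By (7.1), $-\lambda_1-\gamma H$ is a viscosity subsolution of $\mathcal L+|A|^2$. On $\{v>0\}$, the function $|\nu_1|$ is a positive solution. So on that set,
$$\mathcal Lv+2\langle\nabla\log|\nu_1|,\nabla v\rangle\ge0$$
in the viscosity sense. The strong maximum principle gives $v\equiv v_*$ on $M'$. In particular, $\lambda_1\le-v_*/2$ everywhere on $M'$.

Finally, take a pointed limit of $M'$ along points where $x_1$ approaches its supremum. On this limit $x_1$ attains a maximum, so by (7.1) the limit is a hyperplane. This contradicts $\lambda_1\le-v_*/2$. ∎

## 8. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Completeness means that $|u|\to\infty$ at $\partial\Omega$. Since $\Omega$ is convex, $\mathbb R^n\setminus\Omega$ has at most two components, each with connected boundary. Let $F$ be the union of those components along whose boundary $u\to-\infty$. Let $K_0$ be the union of the epigraph and $F\times\mathbb R$.

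Then $\partial K_0=M$, and $K_t=K_0+te$ sweeps out $(\Omega\cup F)\times\mathbb R$. The set $\Omega\cup F$ is $\Omega$, a half-space, or $\mathbb R^n$. So the flow is admissible and Theorem C applies.

In case (1), $M$ is convex. In case (3), $F=\emptyset$ and $\Omega$ lies in a slab, so $M$ is convex by Theorem 7.1.

Consider case (2). The rescaled flows $K^R_t=R^{-1}K_{R^2t}$ satisfy $K^R_t+se=K^R_{t+s/R}$. Hence every blow-down is invariant under translation by $\mathbb Re$. The singular set of the cone therefore contains a line, which forces $n-7\ge1$. Also $\Omega=\mathbb R^n$, since otherwise $M$, and with it the nonflat cone, would lie in a half-space. ∎

*Proof of Corollary B.* Since $U=\mathbb R^{n+1}$, case (3) of Theorem C does not occur. We have just excluded case (2) for $n\le7$.

Suppose instead that $\lambda_1+\dots+\lambda_{n-1}\ge0$. This inequality passes to the regular part of any blow-down cone. There $H=0$, so $\lambda_n\le0$ and hence $A=0$. Since the singular set has dimension at most $n-7$, the cone is a hyperplane. So case (2) is again excluded.

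The blow-down is therefore a cylinder $S^m\times\mathbb R^{n-m}$. Its axis contains $e$, so $1\le m\le n-1$. Now (Q4) gives convexity, noncollapsing, the symmetry and the list of models, since spheres and ovals become extinct.

Uniform $k$-convexity passes to the cylinder, which has $n-m$ vanishing principal curvatures. Thus $n-m\le k-1$, that is, $m+1\ge n-k+2$. ∎
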